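\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{qn}[theorem]{Question}

\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\betti}{\beta_1^{(2)}}

\begin{document}

\title{Controlled Floyd Separation, $\ell^p$-Cohomology and Groups with a Law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that analytic traces of negative curvature in a finitely generated group $G$ force geometric ones. Let $1<p<\infty$.\\
1) If $G$ is non-amenable and has an unbounded quasi-cocycle into $\ell^p(G)$, then it has uncountably many uniformly Morse geodesic rays. These are pairwise Floyd separated with respect to quasigeodesics, in the sense of Das and Mj. In particular, positive first $\ell^2$-Betti number implies the existence of Morse geodesics.\\
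2) If the first reduced $\ell^p$-cohomology of $G$ is non-zero, then all asymptotic cones of $G$ have cut points.\\
3) If $G$ satisfies a law, for instance if it has finite exponent, then its first $\ell^2$-Betti number and its first reduced $\ell^p$-cohomology vanish.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

Das and Mj \cite{dm} weakened non-triviality of the Floyd boundary by measuring Floyd distance along quasigeodesics only. They built a group with uncountably many Morse rays, pairwise separated in this controlled sense, whose ordinary Floyd boundary is a point and which is not relatively hyperbolic. The purpose of this paper is to show that such rays exist under very general analytic hypotheses. Let $G$ be a finitely generated group and let $1<p<\infty$. We prove the following.

\begin{enumerate}
\item[(A)] Suppose that $G$ is non-amenable and has an unbounded quasi-cocycle into $\ell^p(G)$. Then $G$ has uncountably many geodesic rays with a common Morse gauge, pairwise Floyd separated with respect to quasigeodesics. See Theorem \ref{main}.
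\item[(B)] Suppose that the first reduced $\ell^p$-cohomology $\overline H^1_p(G)$ is non-zero. Then every asymptotic cone of $G$ has a cut point. Here $G$ is allowed to be amenable. See Theorem \ref{cones}.
\end{enumerate}

No finite presentation, torsion-freeness or action on a hyperbolic space is assumed. There are several consequences.

\begin{enumerate}
\item If $G$ satisfies a law, then $\overline H^1_p(G)=0$ for all $p$, and the first $\ell^2$-Betti number $\betti(G)$ is zero. This covers every finitely generated group of finite exponent (Corollary \ref{law}).
\item If $\betti(G)>0$, then $G$ has Morse geodesics. This applies to every finitely generated group measure equivalent to a non-abelian free group or to a free product of two infinite groups (Corollary \ref{betti}).
\item The conclusion of (A) cannot be improved to the existence of a Morse element, a non-trivial Floyd boundary or a non-degenerate hyperbolically embedded subgroup (Corollary \ref{torsion}).
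\end{enumerate}

The idea is simplest for a function $f$ on $G$ that has $\ell^p$ gradient and is non-constant at infinity. We place translates of $f$ along a path so that each of them increases by a definite amount along it. The gradient of $f$ is large only on a small set. If the path is sufficiently random, then at any given point of $G$ only a few of the translates have large gradient. Their sum therefore grows linearly along the path and is almost flat far away from it. A detour far from the path must then be very long. Three tools make this work for quasi-cocycles, uniformly in position and scale:
\begin{enumerate}
\item The spectral gap of a non-amenable group \cite{kesten}.
\item A counting lemma for words avoiding forbidden subwords \cite{miller}.
\item A dyadic decomposition of the defect of a quasi-cocycle.
\end{enumerate}

\subsection{History of the Problem}
A non-elementary relatively hyperbolic group has non-trivial Floyd boundary for a suitable exponential scaling function \cite{ger}. Such a boundary gives non-zero $\ell^p$-cohomology for large $p$ (see \cite{puls}). Any non-trivial Floyd boundary gives free subgroups \cite{karlsson} and cut points in all asymptotic cones \cite[Proposition 4.28]{oos}. Olshanskii, Osin and Sapir asked whether it forces relative hyperbolicity \cite[Problem 7.11]{oos}, which motivated \cite{dm}. We are concerned with another converse:

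\begin{qn}\label{qn} How much of the Floyd boundary can be recovered from $\ell^p$-cohomology or from $\ell^p$-valued quasi-cocycles?\end{qn}

The boundary itself cannot be recovered, because there are torsion groups with $\betti>0$ \cite{lo}. Statement (A) shows that its controlled version can.

Groups with an unbounded quasi-cocycle into $\ell^2(G)$ were studied by Thom \cite{thom}. They include the groups with $\betti>0$ and the acylindrically hyperbolic groups \cite{bbf,ho}. For the latter, the existence of Morse geodesics is due to Sisto \cite{sisto}. Fink \cite{fink} found Morse geodesics in certain torsion groups given by graded small cancellation presentations.

For groups with a law, $\betti$ was known to vanish in special cases:
\begin{enumerate}
\item amenable groups (Cheeger and Gromov \cite{cg}),
\item torsion-free groups satisfying a weak form of the Atiyah conjecture (Peterson and Thom \cite{pt}),
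\item Burnside groups of large prime exponent (Feldkamp and Kionke \cite{fk}),
\item free Burnside groups of large odd exponent, which have cost one (Donoso-Echenique and Silva \cite{des}).
\end{enumerate}
We know of no earlier result covering all laws, or all groups of finite exponent. We pass from cut points to laws by a theorem of Dru\c tu and Sapir \cite{ds}. The use of boundary values along random walks in Section \ref{ac} follows Gournay \cite{gournay}. The recurrence criterion for the Morse property in Section \ref{cfs} is of the kind found in \cite[Proposition 3.24]{dms}.

\subsection{Notation}
\begin{enumerate}
\item $S$ is a finite symmetric generating set of $G$, and $\Gamma$ is the Cayley graph. The word length is $|g|$ and $d(x,y)=|x^{-1}y|$.
\item $|\sigma|$ is the length of an edge path $\sigma$.
\item Functions are real valued, and $G$ acts on them by $(g\xi)(x)=\xi(g^{-1}x)$.
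\item $1/p+1/p'=1$, and $\la\cdot,\cdot\ra$ is the pairing of $\ell^p(G)$ with $\ell^{p'}(G)$.
\item $\mu$ is the uniform measure on $S$, and $X_n=s_1\cdots s_n$ is the simple random walk.
\end{enumerate}

\section{Preliminaries}\label{prelim}

\subsection{Morse Geodesics and Floyd Separation}

\begin{defn} A quasigeodesic $\gamma$ is {\bf Morse} with {\bf gauge} $N$ if, for all $\kappa\ge1$, each $(\kappa,\kappa)$-quasigeodesic with endpoints on $\gamma$ lies in the $N(\kappa)$-neighborhood of $\gamma$. Two rays are {\bf asymptotic} if their Hausdorff distance is finite.\end{defn}

We use the following standard facts; see \cite[Section 2]{cordes}. The constants and gauges produced depend only on those given.
\begin{enumerate}
\item A Morse quasigeodesic ray starting at $1$ lies at bounded Hausdorff distance from a Morse geodesic ray starting at $1$.
\item Subsegments of a Morse geodesic are Morse.
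\item A geodesic triangle with two Morse sides is slim, and its third side is Morse.
\end{enumerate}

Fix any Floyd scaling function. It gives each edge of $\Gamma$ a positive length that depends on the distance of the edge from $1$.

\begin{defn}\cite{dm} Geodesic rays $\gamma,\gamma'$ starting at $1$ are {\bf Floyd separated with respect to quasigeodesics} if, for each $\kappa$, the Floyd lengths of $(\kappa,\kappa)$-quasigeodesic edge paths from $\gamma(i)$ to $\gamma'(j)$ stay bounded away from zero as $i,j\to\infty$.\end{defn}

The next lemma is essentially observed in \cite{dm}.

\begin{lemma}\label{sep} Two non-asymptotic Morse geodesic rays $\gamma,\gamma'$ starting at $1$ are Floyd separated with respect to quasigeodesics.\end{lemma}

\begin{proof} By the facts above, a $(\kappa,\kappa)$-quasigeodesic edge path from $\gamma(i)$ to $\gamma'(j)$ lies in the $D$-neighborhood of $\gamma\cup\gamma'$, with $D$ independent of $i,j$. So it has a vertex within $D+1$ of both rays. Such vertices form a bounded set, for otherwise the Morse property would make the rays asymptotic. For large $i,j$ the path therefore contains an edge from a fixed finite set. \end{proof}

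\begin{theorem}\label{known}
\begin{enumerate}
\item \cite[Proposition 3.24]{dms} If $G$ has a bi-infinite Morse geodesic, then every asymptotic cone of $G$ has a cut point.
\item \cite[Section 6]{ds} If $G$ satisfies a law and is not virtually cyclic, then no asymptotic cone of $G$ has a cut point.
\end{enumerate}
\end{theorem}

A Morse ray yields a bi-infinite Morse geodesic, as a limit of its translates.

\subsection{Quasi-cocycles and $\ell^p$-Cohomology}

\begin{defn} A map $q:G\to\ell^p(G)$ is a {\bf quasi-cocycle} if
$$\sup_{g,h}\|q(gh)-q(g)-gq(h)\|_p<\infty .$$\end{defn}

After multiplying $q$ by a positive constant, we always assume that this supremum is at most $1$ and that $\|q(s)\|_p\le1$ for $s\in S\cup\{1\}$. Put
$$b(x,y)=xq(x^{-1}y),\qquad \partial(x,y,z)=b(x,y)+b(y,z)-b(x,z).$$
Both maps are $G$-equivariant, and
\begin{equation}\label{norms}
\|\partial(x,y,z)\|_p\le1,\qquad \|b(x,y)\|_p\le 2d(x,y)+1.
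\end{equation}

Let $D_p(G)$ be the space of functions $f$ on $G$ whose gradient, a function on the edges of $\Gamma$, is $p$-summable. Give it the seminorm $\|\nabla f\|_p$. The {\bf first reduced $\ell^p$-cohomology} $\overline H^1_p(G)$ is the quotient of $D_p(G)$ by the closure of the finitely supported functions. This closure contains $\ell^p(G)+\R$. We have $\betti(G)>0$ if and only if $\overline H^1_2(G)\ne0$ \cite{bv}, and in that case $G$ is non-amenable \cite{cg}.

\begin{lemma}\label{cocycle} If $\overline H^1_p(G)\neq0$, then $G$ has an unbounded cocycle into $\ell^p(G)$.\end{lemma}

\begin{proof} Take $f\in D_p(G)$ with non-zero class, and put $\check f(x)=f(x^{-1})$. Then $g\mapsto g\check f-\check f$ is a cocycle into $\ell^p(G)$. If it were bounded it would be a coboundary, because $\ell^p$ is uniformly convex. This would give $f\in\ell^p(G)+\R$. \end{proof}

\subsection{Random Walks}\label{rw}
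In this subsection $G$ is non-amenable. By Kesten's theorem \cite{kesten} and interpolation, the operator $\sum_s\mu(s)s$ on $\ell^p(G)$ has norm $\rho<1$.

Suppose that a random element $X$ of $G$ is a product of fixed elements and $k$ independent steps of the walk. Then its law acts on $\ell^p(G)$ with norm at most $\rho^k$. Let $\xi$ be a random vector independent of $X$ with $\|\xi\|_p\le K$, and let $w\in\ell^{p'}(G)$ be a unit vector. Since $|\la X\xi,w\ra|\le\la X|\xi|,|w|\ra$, we get
\begin{equation}\label{gap}
\E|\la X\xi,w\ra|\le\rho^kK,\qquad \sup_h\Prob(X=h)\le\rho^k .
\end{equation}

\begin{lemma}\label{onesided} Let $C_0=2/(1-\rho)$. For every $n$ and every unit vector $w\in\ell^{p'}(G)$,
$$\E|\la b(1,X_n),w\ra|\le C_0,\qquad \E|\la b(X_n,1),w\ra|\le C_0+2 .$$\end{lemma}

\begin{proof} For $k<n$ we have $b(X_k,X_n)-b(X_{k+1},X_n)=X_k\xi_k$, where
$$\xi_k=q(s_{k+1})-\partial(1,s_{k+1},s_{k+1}\cdots s_n).$$
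Put $\xi_n=q(1)$. Then $b(1,X_n)=\sum_{k=0}^nX_k\xi_k$. Each $\xi_k$ has norm at most $2$ and is independent of $X_k$, so \eqref{gap} gives the first bound. The second follows from $b(X_n,1)+b(1,X_n)=\partial(1,X_n,1)+b(1,1)$. \end{proof}

\subsection{Forbidden Words}
The following is a weighted form of a well-known argument of Golod--Shafarevich type; compare \cite{miller}.

\begin{lemma}\label{avoid} Let letters be drawn independently from a probability measure on a finite alphabet. Suppose that for each $n\ge1$ a set of words of length $n$, of probability at most $4^{-n}$, is declared forbidden. Then there is a probability measure $\theta$ on the infinite sequences with no forbidden subword, such that $\theta(E)\le2^n\Prob(E)$ for every event $E$ depending on the first $n$ letters.\end{lemma}

\begin{proof} Let $\pi_n$ be the probability that the first $n$ letters contain no forbidden subword, with $\pi_0=1$. We claim that $\pi_{n+1}\ge\pi_n/2$. If this holds for smaller indices, then $\pi_{n+1-k}\le2^{k-1}\pi_n$ for $1\le k\le n+1$. A forbidden subword created by the last letter is a suffix, and what precedes it has no forbidden subword. Hence
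$$\pi_{n+1}\ge\pi_n-\sum_{k=1}^{n+1}4^{-k}\pi_{n+1-k}\ge\pi_n/2 .$$
Now condition on the first $n'\ge n$ letters having no forbidden subword. The conditional probability of $E$ is at most $\Prob(E)\pi_{n'-n}/\pi_{n'}\le2^n\Prob(E)$. Let $\theta$ be a weak limit point of these conditional measures as $n'\to\infty$. \end{proof}

\section{The Main Construction}\label{constr}

Throughout this section and the next, $G$ is non-amenable and $q:G\to\ell^p(G)$ is an unbounded quasi-cocycle. We construct paths in two steps:
\begin{enumerate}
\item We pick an element $g$ on which $q$ is very large, and join copies of $g$ by long random connectors.
\item We forbid the rare sequences of connectors that cancel $q(g)$, or that are correlated with one of the other vectors produced by $q$.
\end{enumerate}

\subsection{Choice of Constants}
Choose an integer $J\ge1$ with $(|S|+1)^{4/J}\le\rho^{-1/2}$, and put
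$$A=2J+2,\qquad A'=\frac{2A}{2^{1/p}-1},\qquad C_1=C_0+4 .$$
These depend only on $G$, $S$ and $p$. Since $q$ is unbounded, there are $g\in G$ and a unit vector $w\in\ell^{p'}(G)$ with finite support $W$ such that
\begin{equation}\label{M}
M:=\la q(g),w\ra\ge\max\{256\,C_1,\,4A'\}.
\end{equation}
Finally, let $m\ge|g|$ be a large integer, to be fixed in Lemma \ref{rare}. Put $L=m+|g|\le2m$.

Our alphabet is the support of $\mu^{*m}$, with the measure $\mu^{*m}$. A finite or infinite sequence of letters $u_1,u_2,\dots$ determines points and test vectors
$$c_0=1,\qquad c_t=c_{t-1}\,g\,u_t,\qquad w_t=c_tw .$$
Note that $d(c_{t-1},c_t)\le L$.

\subsection{The Forbidden Words}
For a word $u_1\dots u_n$ define
$$\alpha^+=\la b(c_{n-1},c_n),w_0\ra-M\cdot\mathbf 1_{n=1},\qquad \alpha^-=\la b(c_0,c_1),w_n\ra .$$
For $k\ge1$ consider the finite family of vectors
$$\Xi_k=\{q(y),\ \partial(1,y,z)\ :\ |y|,|z|\le kL\}.$$
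For $\xi\in\ell^p(G)$ put
$$a_\xi(h)=|\la\xi,hw\ra|,\qquad E_n(\xi)=\{h\in G: a_\xi(h)>2^{-n}\}.$$
Since $\la\xi,hw\ra=\sum_{y\in W}w(y)\xi(hy)$, we have
\begin{equation}\label{coeff}
\|a_\xi\|_p\le\|w\|_1\|\xi\|_p .
\end{equation}
Let $B_n$ be the union of $WW^{-1}$ and the sets $E_n(\xi)^{-1}E_n(\xi)$, for all $\xi\in\Xi_k$ with $Jk\le n$.

\begin{defn} The word $u_1\dots u_n$ is {\bf forbidden} if
$$\max\{|\alpha^+|,|\alpha^-|\}>2^{-n}M/8\qquad\text{or}\qquad c_n\in B_n .$$
An infinite sequence with no forbidden subword is {\bf admissible}.\end{defn}

\begin{lemma}\label{rare} If $m$ is large enough, then for every $n\ge1$ the forbidden words of length $n$ have probability at most $4^{-n}$.\end{lemma}

\begin{proof} We first show that
\begin{equation}\label{alpha}
\E|\alpha^\pm|\le C_1\,8^{1-n}.
\end{equation}
Let $n=1$ and write $u=u_1$. Splitting $b(1,gu)$ at $g$ gives
$$|\alpha^+|\le1+|\la b(1,u),g^{-1}w\ra| .$$
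Splitting $b(u^{-1}g^{-1},1)$ at $u^{-1}$ gives
$$|\alpha^-|\le1+|\la u^{-1}g^{-1}q(g),w\ra|+|\la b(u^{-1},1),w\ra| .$$
Both $u$ and $u^{-1}$ have the law of $X_m$. So Lemma \ref{onesided} and \eqref{gap} give \eqref{alpha} as soon as $\rho^m\|q(g)\|_p\le1$.

For $n\ge2$ write
$$\alpha^+=\la c_{n-1}\,q(gu_n),w\ra,\qquad \alpha^-=\la (c_n^{-1}c_1)\,(c_1^{-1}q(c_1)),w\ra .$$
In each case a vector of norm at most $3L$ is translated by an independent element containing $m(n-1)$ steps of the walk. So $\E|\alpha^\pm|\le3L\rho^{m(n-1)}$, which gives \eqref{alpha} for all $n\geq2$ once $m$ is large.

By Markov's inequality and \eqref{M}, the first condition for being forbidden has probability at most $128\,C_14^{-n}/M\le4^{-n}/2$.

For the second condition, we may take $k=\lfloor n/J\rfloor$, since the families $\Xi_k$ increase with $k$. If $k\ge1$, the choice of $J$ gives
$$|\Xi_k|\le2(|S|+1)^{2kL}\le2\rho^{-mn/2}.$$
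Each $\xi\in\Xi_k$ has norm at most $3kL\le6nm$. By \eqref{coeff},
$$|E_n(\xi)|\le(2^n\cdot6nm\|w\|_1)^p\le(24m\|w\|_1)^{pn}.$$
Thus \eqref{gap} gives
$$\Prob(c_n\in B_n)\le|W|^2\rho^{mn}+2\rho^{mn/2}(24m\|w\|_1)^{2pn}.$$
For large $m$ this is at most $4^{-n}/2$ for all $n\ge1$. \end{proof}

Fix such an $m$, with $\rho^m\le1/4$ as well. Lemma \ref{avoid} and \eqref{gap} give a probability measure $\theta$ on admissible sequences such that
\begin{equation}\label{spread}
\theta(c_n=h)\le2^{-n}\qquad\text{for all $n$ and all $h\in G$.}
\end{equation}

\subsection{Properties of Admissible Sequences}
Fix an admissible sequence. None of the constants below depends on it. For $0\le i<j$ put
$$v_{ij}=\sum_{t=i}^{j-1}w_t .$$
For $t<t'$, admissibility of the subword $u_{t+1}\dots u_{t'}$ gives $c_t^{-1}c_{t'}\notin B_{t'-t}$. In particular, the supports $c_tW$ of the vectors $w_t$ are pairwise disjoint.

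The next lemma says that a translate of a vector of $\Xi_k$ can detect only about $k$ of the test vectors, wherever in $G$ it is placed.

\begin{lemma}\label{local} Let $k\ge1$, $0\le i<j$ and $x\in G$.
\begin{enumerate}
\item If $d(x,y),d(x,z)\le kL$, then $|\la\partial(x,y,z),v_{ij}\ra|\le Ak^{1/p'}$.
\item There are finite numbers $\epsilon(k,R)$, for $R\ge0$, with $\epsilon(k,R)\to0$ as $R\to\infty$, having the following property. If $d(x,y)\le kL$ and $d(x,c_t)\ge R$ for all $t$, then $|\la b(x,y),v_{ij}\ra|\le\epsilon(k,R)$.
\end{enumerate}
\end{lemma}

\begin{proof} In both cases the vector in question is $x\xi$ for some $\xi\in\Xi_k$. Put
$$a_t=|\la x\xi,w_t\ra|=a_\xi(x^{-1}c_t),$$
and let $t_0$ maximize $a_t$ over $i\le t<j$. We claim that, for $t$ in this range,
\begin{equation}\label{decay}
a_t\le2^{-|t-t_0|}\qquad\text{whenever } |t-t_0|\ge Jk .
\end{equation}
Otherwise, with $n=|t-t_0|$, both $x^{-1}c_t$ and $x^{-1}c_{t_0}$ lie in $E_n(\xi)$. Then $c_t^{-1}c_{t_0}$ and its inverse lie in $B_n$, contradicting admissibility.

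(1) The indices covered by \eqref{decay} contribute at most $2$ to $\sum a_t$. There are fewer than $2Jk$ other indices. The corresponding $w_t$ are unit vectors with disjoint supports and $\|\xi\|_p\le1$. So these indices contribute at most $(2Jk)^{1/p'}$, by H\"older's inequality. The total is at most $Ak^{1/p'}$.

(2) Let $\delta$ be the supremum of $a_\xi(h)$ over $\xi\in\Xi_k$ and $|h|\ge R$. Since $\Xi_k$ is finite, \eqref{coeff} shows that $\delta$ is finite and tends to $0$ as $R\to\infty$. Every $a_t$ is at most $\delta$. By \eqref{decay} we may take
$$\epsilon(k,R)=2Jk\,\delta+2\sum_{n\ge1}\min\{\delta,2^{-n}\}.\qedhere$$
\end{proof}

\begin{lemma}\label{dyadic} Let $n,k\ge1$, and let $z_0,\dots,z_n\in G$ satisfy $d(z_{l-1},z_l)\le kL$ for all $l$. Then
$$\Big|\Big\la b(z_0,z_n)-\sum_{l=1}^nb(z_{l-1},z_l),\ v_{ij}\Big\ra\Big|\le A'\,n\,k^{1/p'} .$$\end{lemma}

\begin{proof} Merge consecutive chords $(z_{l-1},z_l)$ in pairs, leaving the last one alone if their number is odd. Repeat until only $(z_0,z_n)$ remains. Round $r\ge1$ makes at most $n2^{1-r}$ merges. Each merge introduces one term $\partial(x,y,z)$ with $d(x,y),d(x,z)\le2^rkL$. By Lemma \ref{local}(1), the total is at most
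$$\sum_{r\ge1}n2^{1-r}A(2^rk)^{1/p'}=2Ank^{1/p'}\sum_{r\ge1}2^{-r/p}=A'nk^{1/p'}.\qedhere$$
\end{proof}

\begin{lemma}\label{signal} For all $0\le i<j$ we have $\la b(c_i,c_j),v_{ij}\ra\ge j-i$.\end{lemma}

\begin{proof} Fix $t$ with $i\le t<j$, and consider the numbers $\la b(c_l,c_{l+1}),w_t\ra$. For $l\ge t$, this number is the $\alpha^+$ of the subword $u_{t+1}\dots u_{l+1}$, plus $M$ if $l=t$. For $l<t$, it is the $\alpha^-$ of the subword $u_{l+1}\dots u_t$. By admissibility,
$$\sum_{l=i}^{j-1}\la b(c_l,c_{l+1}),w_t\ra\ge M-2\sum_{n\ge1}2^{-n}M/8=3M/4 .$$
Sum over $t$, and apply Lemma \ref{dyadic} to $c_i,\dots,c_j$ with $k=1$. This gives
$$\la b(c_i,c_j),v_{ij}\ra\ge(3M/4-A')(j-i).$$
The coefficient is at least $1$ by \eqref{M}. \end{proof}

\section{Controlled Floyd Separation}\label{cfs}

We can now prove (A).

\begin{theorem}\label{main} Let $G$ be a finitely generated non-amenable group with an unbounded quasi-cocycle into $\ell^p(G)$, where $1<p<\infty$. Then $G$ has uncountably many pairwise non-asymptotic geodesic rays starting at $1$, all Morse with the same gauge. For every Floyd scaling function, any two of them are Floyd separated with respect to quasigeodesics.\end{theorem}

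The main step is the following inequality. For an admissible sequence and an edge path $\sigma$, let $n_R(\sigma)$ be the number of vertices of $\sigma$, counted with multiplicity, within distance $R$ of $\{c_t:t\ge0\}$.

\begin{prop}\label{key} For every $\eta>0$ there are an integer $R$ and a constant $C$ with the following property. For every admissible sequence, all $0\le i<j$ and every edge path $\sigma$ from $c_i$ to $c_j$,
$$j-i\le\eta|\sigma|+C\,n_R(\sigma)+C .$$\end{prop}

\begin{proof} Choose $k$ with $A'k^{-1/p}\le\eta/2$. Then choose $R$ with $\epsilon(k,R)\le\eta/2$. Cut $\sigma$ at vertices $z_0=c_i,\dots,z_n=c_j$ into pieces of length at most $kL$, with $1\le n\le|\sigma|/(kL)+1$. By Lemmas \ref{signal} and \ref{dyadic},
$$j-i\le A'nk^{1/p'}+\sum_{l=1}^n|\la b(z_{l-1},z_l),v_{ij}\ra| .$$
The first term is at most $\eta|\sigma|/2+A'k$. By Lemma \ref{local}(2), every summand is at most $\epsilon(k,0)$, and all but at most $n_R(\sigma)$ of them are at most $\eta/2$. Since $n\le|\sigma|+1$, the inequality follows. \end{proof}

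\begin{proof}[Proof of Theorem \ref{main}] Let $(c_t)$ come from an admissible sequence.

\smallskip
\noindent{\bf Step 1: $(c_t)$ is a quasigeodesic.} Apply Proposition \ref{key} with $\eta=1$ to a geodesic from $c_i$ to $c_j$. This bounds $j-i$ by a fixed linear function of $d(c_i,c_j)$. In the other direction, $d(c_i,c_j)\le L(j-i)$.

\smallskip
\noindent{\bf Step 2: $(c_t)$ is Morse.} Consider a $(\kappa,\kappa)$-quasigeodesic with endpoints in $\{c_t\}$. Join its values at integer times by geodesics. This replaces it by an edge path $\sigma$ with the same endpoints, at Hausdorff distance at most $K$ from it, in which every subpath from $x$ to $y$ has length at most $K(d(x,y)+1)$. The constant $K$ depends only on $\kappa$.

Let $R,C$ be given by Proposition \ref{key} for $\eta=1/(2KL)$. Let $\sigma'$ be a subpath of $\sigma$ whose endpoints are within $R$ of $\{c_t\}$ and whose interior vertices are not. Say its endpoints are within $R$ of $c_i$ and $c_j$, where $i\le j$ after reversing $\sigma'$ if necessary. Then
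\begin{equation}\label{excursion}
|\sigma'|\le K\big(L(j-i)+2R+1\big).
\end{equation}
If $i<j$, extend $\sigma'$ by two geodesics to a path from $c_i$ to $c_j$. The new path has length at most $|\sigma'|+2R$, and at most $2R+2$ of its vertices are within $R$ of $\{c_t\}$. Proposition \ref{key} and \eqref{excursion} give
$$j-i\le\tfrac12(j-i)+\eta\big(K(2R+1)+2R\big)+C(2R+3).$$
So $j-i$ is bounded in terms of $\kappa$, and by \eqref{excursion} so is $|\sigma'|$. Hence $\sigma$ lies in a neighborhood of $\{c_t\}$ whose radius depends only on $\kappa$.

It follows that $(c_t)$ is at bounded Hausdorff distance from a Morse geodesic ray starting at $1$. The gauge is the same for all admissible sequences.

\smallskip
\noindent{\bf Step 3: There are uncountably many asymptoty classes.} Fix a geodesic ray $\gamma$ starting at $1$ and a number $D$. We have $|c_n|\le Ln$, and only $O(n)$ elements of length at most $Ln$ lie within $D$ of $\gamma$. By \eqref{spread},
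$$\theta\big(d(c_n,\gamma)\le D\big)=O(n2^{-n}).$$
Thus the admissible sequences asymptotic to $\gamma$ form a $\theta$-null set. Countably many classes therefore cannot contain all admissible sequences.

\smallskip
Choose one ray from each class that occurs. Lemma \ref{sep} gives the last assertion. \end{proof}

Non-amenability cannot be dropped. The group $\mathbb Z^2$ has unbounded cocycles into $\ell^2(\mathbb Z^2)$ and has no Morse ray.

\section{Asymptotic Cones}\label{ac}

We now prove (B). Without a spectral gap, Lemma \ref{avoid} is unavailable. We use a typical random walk path instead, and estimates on average replace the uniform ones. This section is independent of Sections \ref{constr} and \ref{cfs}.

\begin{theorem}\label{cones} Let $G$ be a finitely generated group with $\overline H^1_p(G)\ne0$ for some $1<p<\infty$. Then $G$ is not virtually nilpotent, and every asymptotic cone of $G$ has a cut point.\end{theorem}

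\begin{proof} Reduced $\ell^p$-cohomology in degree one is a quasi-isometry invariant and vanishes for polycyclic groups \cite{tessera}. So $G$ is not virtually nilpotent. By the theorems of Gromov and Varopoulos \cite{vsc}, the numbers
$$m_k=\sup_h\mu^{*k}(h)$$
tend to zero faster than any negative power of $k$.

Let $f\in D_p(G)$ have non-zero class, and put $F(x)=\max_{s\in S}|f(xs)-f(x)|$. Then $F\in\ell^p(G)$. Let $F_R$ equal $F$ on $\{|x|\ge R\}$ and $0$ elsewhere. Extend the random walk to a two-sided path $(X_t)_{t\in\mathbb Z}$ with independent increments and $X_0=1$. The shift on the increments is ergodic.

\smallskip
\noindent{\bf Step 1: Boundary values.} By H\"older's inequality, $\E F(xX_k)\le m_k^{1/p}\|F\|_p$ for $k\geq0$ and all $x$. This is summable in $k$, so $f(xX_k)$ converges almost surely and in $L^1$.

Suppose that $\lim f(X_k)$ is almost surely a constant $a$. The walk visits each $x$ with positive probability, so $\lim f(xX_k)=a$ as well. Therefore
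$$|f(x)-a|\le\sum_{k\ge0}\E F(xX_k).$$
By dominated convergence the right side tends to $0$ as $x\to\infty$. Let $f_\epsilon$ be the truncation of $f$ to $[a-\epsilon,a+\epsilon]$. Then $f-f_\epsilon$ is finitely supported, and $\|\nabla f_\epsilon\|_p\to0$ as $\epsilon\to0$. So $f$ has zero class, a contradiction.

Thus $\Delta=\lim_k\,(f(X_k)-f(X_{-k}))$ is the difference of two independent non-constant random variables. Write $\E|\Delta|=2c>0$.

\smallskip
\noindent{\bf Step 2: A lower bound.} Choose $j$ such that $Y=\sum_{|k|\ge j}F(X_k)$ has mean less than $c/2$. Let $\Delta_t$ and $Y_t$ be the shifts of $\Delta$ and $Y$ by time $t$. For rational $\delta\in(0,1/2]$, let $T=T(\delta,n)$ be the set of integers $t$ with $|t|\le\delta n$. If $n\ge2j$ and $t\in T$, then
$$|f(X_t^{-1}X_n)-f(X_t^{-1}X_{-n})|\ge|\Delta_t|-Y_t .$$
By the ergodic theorem, almost surely, for each $\delta$ and all large $n$,
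\begin{equation}\label{lower}
\sum_{t\in T}|f(X_t^{-1}X_n)-f(X_t^{-1}X_{-n})|\ge c|T| .
\end{equation}

\smallskip
\noindent{\bf Step 3: An upper bound.} Fix an integer $P\ge2p$, and put $\psi_R(h)=\|F_R\cdot hF_R\|_{P/2}$. Then
$$\sum_h\psi_R(h)^{P/2}=\|F_R\|_{P/2}^P<\infty .$$
By Jensen's inequality, $\E\psi_R(X_k)\le m_k^{2/P}\|F_R\|_{P/2}^2$. Hence
$$Z_R=\|F\|_P^{P-2}\sum_{k\ge0}(k+1)^P\psi_R(X_k)$$
has finite mean, and $\eta_R:=\E Z_R+1/(R+1)$ tends to $0$ as $R\to\infty$.

Expand $\|\sum_{t\in T}X_tF_R\|_P^P$ as a sum over $P$-tuples in $T$. At most $(k+1)^P$ tuples have least entry $t$ and greatest entry $t+k$. By H\"older's inequality each of them contributes at most $\|F\|_P^{P-2}\psi_R(X_t^{-1}X_{t+k})$. So the whole sum is bounded by the sum of the shifts of $Z_R$ by the times $t\in T$. By the ergodic theorem, almost surely, for each $\delta$, each integer $R\ge0$ and all large $n$,
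\begin{equation}\label{upper}
\Big\|\sum_{t\in T}X_tF_R\Big\|_P^P\le\eta_R|T| .
\end{equation}

\smallskip
\noindent{\bf Step 4: Detours are long.} Let $\sigma$ be an edge path from $X_{-n}$ to $X_n$ that stays at distance at least $R$ from every $X_t$ with $t\in T$. Erasing loops, we may assume that $\sigma$ is simple. The left side of \eqref{lower} is at most $\sum_z\sum_{t\in T}F_R(X_t^{-1}z)$, where $z$ runs over the initial vertices of the edges of $\sigma$. By H\"older's inequality and \eqref{upper},
$$c|T|\le|\sigma|^{1-1/P}(\eta_R|T|)^{1/P}.$$
So almost surely, for each $\delta$ and $R$ and all large $n$, every such path satisfies
\begin{equation}\label{detour}
|\sigma|\ge K_R\,\delta n,\qquad\text{where } K_R=(c^P/\eta_R)^{1/(P-1)}.
\end{equation}
Note that $K_R\to\infty$ as $R\to\infty$.

The case $R=0$ shows that $d(X_{-n},X_n)$ grows linearly. By Kingman's theorem, $|X_n|/n$ and $|X_{-n}|/n$ converge almost surely to the same constant, which must then be positive. Fix one path $(X_t)$ with all these properties.

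\smallskip
\noindent{\bf Step 5: The cut point.} Consider an asymptotic cone with ultrafilter $\omega$ and scaling factors $d_n\to\infty$. We may take the $d_n$ to be integers and the basepoint to be $o=\lim^\omega 1$. The points $x=\lim^\omega X_{-d_n}$ and $y=\lim^\omega X_{d_n}$ differ from $o$.

Suppose that $o$ is not a cut point. Then $x$ and $y$ are joined by a path at distance more than $4\delta$ from $o$, for some rational $\delta\in(0,1/2]$. Choose finitely many points along it with consecutive distances less than $\delta$. Lift them to $\Gamma$ and join the lifts by geodesics. For $\omega$-almost all $n$ this gives a path from $X_{-d_n}$ to $X_{d_n}$ that avoids the ball of radius $3\delta d_n$ about $1$ and has length at most $Kd_n$, with $K$ independent of $n$.

This path stays at distance at least $2\delta d_n$ from the points $X_t$ with $|t|\le\delta d_n$. By \eqref{detour}, $K\ge K_R\delta$ for every $R$. This is impossible. \end{proof}

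\section{Laws and the First $\ell^2$-Betti Number}

\begin{cor}\label{law} Let $G$ be a finitely generated group satisfying a law, and let $1<p<\infty$. Then $\overline H^1_p(G)=0$ and $\betti(G)=0$. If $G$ is non-amenable, then every quasi-cocycle $G\to\ell^p(G)$ is bounded.

The same conclusions hold for every finitely generated group having an asymptotic cone without cut points.\end{cor}

\begin{proof} If some cone has no cut point, then $\overline H^1_p(G)=0$ by Theorem \ref{cones}. The case $p=2$ gives $\betti(G)=0$. The statement on quasi-cocycles follows from Theorem \ref{main} and Theorem \ref{known}(1).

A group with a law has such a cone by Theorem \ref{known}(2), unless it is virtually cyclic. In that case it is amenable, and $\overline H^1_p(G)=0$ by the first assertion of Theorem \ref{cones}. \end{proof}

\begin{cor}\label{betti} The conclusion of Theorem \ref{main} holds for a finitely generated group $G$ in each of the following cases:
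\begin{enumerate}
\item $G$ is non-amenable and $\overline H^1_p(G)\neq0$ for some $1<p<\infty$.
\item $\betti(G)>0$.
\item $G$ is measure equivalent to a free product of two infinite countable groups.
\end{enumerate}
\end{cor}

\begin{proof} Case (1) follows from Lemma \ref{cocycle}, and (2) is a special case of (1). A free product of two infinite groups has $\betti>0$, and this property is invariant under measure equivalence \cite{gab}. So (3) reduces to (2). \end{proof}

Finally, the separation of controlled from ordinary Floyd boundaries found in \cite{dm} also occurs among residually finite torsion groups.

\begin{cor}\label{torsion} For each prime $l$ there is a finitely generated residually finite $l$-group $G$ with $\betti(G)>0$ such that:
\begin{enumerate}
\item $G$ has uncountably many uniformly Morse rays, pairwise Floyd separated with respect to quasigeodesics.
\item $G$ has no Morse element, has trivial Floyd boundary, and has no non-degenerate hyperbolically embedded subgroup. In particular it is not hyperbolic relative to a collection of proper subgroups.
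\end{enumerate}
\end{cor}

\begin{proof} Take the group with $\betti(G)>0$ constructed in \cite[Theorem 1.2]{lo}. Corollary \ref{betti} gives (1). Each of the structures in (2) requires an element of infinite order \cite{karlsson,osin}. \end{proof}

\medskip
\noindent{\bf Concluding Remarks:}
Gromov asked whether $\overline H^1_p$ vanishes for all amenable groups \cite[Section 8.A]{gromov}. Theorem \ref{cones} does not settle this. It shows that a counterexample would satisfy no law and would have cut points in all its asymptotic cones.

Our arguments also use the linear structure of $\ell^p$, so they give no upper bound on cost. It is asked in \cite{des} whether a finitely generated group of finite exponent can have cost greater than one. Corollary \ref{law} answers the corresponding question for $\betti$. A positive answer to the following would deal with cost as well.

\begin{qn} Does every finitely generated group of cost greater than one contain a Morse geodesic?\end{qn}

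\begin{thebibliography}{DMS10}

\bibitem[BBF16]{bbf} M.~Bestvina, K.~Bromberg, and K.~Fujiwara. Bounded cohomology with coefficients in uniformly convex Banach spaces. {\em Comment. Math. Helv.} 91, 2016.

\bibitem[BV97]{bv} M.~Bekka and A.~Valette. Group cohomology, harmonic functions and the first $L^2$-Betti number. {\em Potential Anal.} 6, 1997.

\bibitem[CG86]{cg} J.~Cheeger and M.~Gromov. $L_2$-cohomology and group cohomology. {\em Topology} 25, 1986.

\bibitem[Cor17]{cordes} M.~Cordes. Morse boundaries of proper geodesic metric spaces. {\em Groups Geom. Dyn.} 11, 2017.

\bibitem[DES26]{des} M.~Donoso-Echenique and E.~Silva. Free Burnside groups of large odd exponent have cost 1. arXiv:2608.20472, 2026.

\bibitem[DM14]{dm} S.~Das and M.~Mj. Controlled Floyd separation and non relatively hyperbolic groups. arXiv:1408.0879, 2014.

\bibitem[DMS10]{dms} C.~Dru\c tu, S.~Mozes, and M.~Sapir. Divergence in lattices in semisimple Lie groups and graphs of groups. {\em Trans. Amer. Math. Soc.} 362, 2010. Corrigendum, ibid. 370, 2018.

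\bibitem[DS05]{ds} C.~Dru\c tu and M.~Sapir. Tree-graded spaces and asymptotic cones of groups. {\em Topology} 44, 2005.

\bibitem[Fin17]{fink} E.~Fink. Morse geodesics in torsion groups. Preprint, 2017.

\bibitem[FK22]{fk} C.~Feldkamp and S.~Kionke. On upper bounds for the first $\ell^2$-Betti number. Preprint, 2022.

\bibitem[Gab02]{gab} D.~Gaboriau. Invariants $\ell^2$ de relations d'\'equivalence et de groupes. {\em Publ. Math. IH\'ES} 95, 2002.

\bibitem[Ger12]{ger} V.~Gerasimov. Floyd maps for relatively hyperbolic groups. {\em Geom. Funct. Anal.} 22, 2012.

\bibitem[Gou15]{gournay} A.~Gournay. Boundary values, random walks, and $\ell^p$-cohomology in degree one. {\em Groups Geom. Dyn.} 9, 2015.

\bibitem[Gro93]{gromov} M.~Gromov. {\em Asymptotic invariants of infinite groups}. London Math. Soc. Lecture Note Ser. 182, 1993.

\bibitem[HO13]{ho} M.~Hull and D.~Osin. Induced quasicocycles on groups with hyperbolically embedded subgroups. {\em Algebr. Geom. Topol.} 13, 2013.

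\bibitem[Kar03]{karlsson} A.~Karlsson. Free subgroups of groups with nontrivial Floyd boundary. {\em Comm. Algebra} 31, 2003.

\bibitem[Kes59]{kesten} H.~Kesten. Full Banach mean values on countable groups. {\em Math. Scand.} 7, 1959.

\bibitem[LO11]{lo} W.~L\"uck and D.~Osin. Approximating the first $L^2$-Betti number of residually finite groups. {\em J. Topol. Anal.} 3, 2011.

\bibitem[Mil12]{miller} J.~S. Miller. Two notes on subshifts. {\em Proc. Amer. Math. Soc.} 140, 2012.

\bibitem[OOS09]{oos} A.~Yu. Olshanskii, D.~V. Osin, and M.~V. Sapir. Lacunary hyperbolic groups. {\em Geom. Topol.} 13, 2009.

\bibitem[Osi18]{osin} D.~Osin. Groups acting acylindrically on hyperbolic spaces. {\em Proc. ICM 2018}, arXiv:1712.00814.

\bibitem[PT11]{pt} J.~Peterson and A.~Thom. Group cocycles and the ring of affiliated operators. {\em Invent. Math.} 185, 2011.

\bibitem[Pul07]{puls} M.~Puls. The first $L^p$-cohomology of some groups with one end. {\em Arch. Math.} 88, 2007.

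\bibitem[Sis16]{sisto} A.~Sisto. Quasi-convexity of hyperbolically embedded subgroups. {\em Math. Z.} 283, 2016.

\bibitem[Tes09]{tessera} R.~Tessera. Vanishing of the first reduced cohomology with values in an $L^p$-representation. {\em Ann. Inst. Fourier} 59, 2009.

\bibitem[Tho09]{thom} A.~Thom. Low degree bounded cohomology and $L^2$-invariants for negatively curved groups. {\em Groups Geom. Dyn.} 3, 2009.

\bibitem[VSC92]{vsc} N.~Varopoulos, L.~Saloff-Coste, and T.~Coulhon. {\em Analysis and geometry on groups}. Cambridge University Press, 1992.

\end{thebibliography}

\end{document}
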